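# The elastic exponent of planar percolation is strictly smaller than $t+2\nu$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the bond-bending model of elasticity on site percolation on the triangular lattice. Roux and Sahimi proposed in 1986 that its elastic moduli vanish at the threshold with exponent $T=t+2\nu$, where $t$ is the conductivity exponent and $\nu=4/3$. We show that this relation is false: for some $c>0$ and all $p$ slightly above $p_c$, every elastic modulus is at least $(p-p_c)^{2\nu-c}$ times the conductivity. At $p_c$, we show that the torsional compliance of a large cluster is smaller than its electrical resistance by a power of its size. The proof adapts the comparison of energy forms by which Miller and Yuan proved uniqueness of the resistance form on a CLE gasket.

## 1. Introduction

### 1.1. Overview

The standard lattice model of a randomly diluted solid is the bond-bending model of Kantor and Webman [KW], in which open bonds resist both stretching and changes of the angles between them. Its elastic moduli are expected to vanish like $(p-p_c)^T$. The conductivity of the same network is expected to vanish like $(p-p_c)^t$. The correlation length $L(p)$ diverges like $(p-p_c)^{-\nu}$, with $\nu=4/3$ in the plane.

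Bending moments flow through the network much as currents do, and a unit force acting over a distance $L$ creates moments of order $L$. This suggests that the moduli are comparable to the conductivity divided by $L(p)^2$. Roux [Ro] argued in this way that $T\le t+2\nu$, and he and Sahimi [Sa] proposed that
$$T=t+2\nu. \tag{1.1}$$
Planar simulations are consistent with this: they give $T=3.96\pm0.04$ [ZBS] and $t+2\nu\approx3.98$ [Gr]. In this paper we disprove (1.1) for site percolation on the triangular lattice.

The electrical analogy overlooks the fact that a loop can carry part of a moment as a pair of opposite forces in its two sides. We show that this lowers the compliance by a fixed factor at a positive fraction of all scales.

The method comes from Miller and Yuan [MY, Sections 4–5], who compare two local energy forms on a CLE gasket. They surround each point by an annulus that can only be crossed through boundedly many two-terminal pieces, and show that a harmonic function spends a definite share of its energy in these pieces. A strict gain for one form inside the pieces would then improve the optimal constant in the global comparison. They deduce that there is no gain, so the two forms are proportional. We apply the same mechanism to the electrical and elastic energies. Here the gain is real, and repeating it across scales changes the exponent.

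### 1.2. Main results

Let $\mathbf T=\{x_1+x_2e^{i\pi/3}:x_1,x_2\in\mathbf Z\}$. Distances and diameters refer to the norm $\|x\|=|x_1|\vee|x_2|$, and $B(z,r)=\{x:\|x-z\|\le r\}$. Each site is open with probability $p$, so $p_c=1/2$. We write $\omega$ for the set of open sites. A bond is open if both of its ends are.

For a displacement $u\colon\mathbf T\to\mathbf C$ and a bond $e=\{x,y\}$, define the extension $\alpha_e$ and the rotation $\vartheta_e$ by
$$\frac{u(y)-u(x)}{y-x}=\alpha_e+i\vartheta_e .$$
The elastic energy at a site $x$ is
$$H_x(u)=\sum_{e\ni x}\alpha_e^2+\sum_{e,e'\ni x}(\vartheta_e-\vartheta_{e'})^2,$$
where the sums are over open bonds. We define the conductivity and the smallest elastic modulus by the usual variational formulas (see [JKO]):
$$\sigma(p)=\inf_\phi\,\mathbf E_p\Big[\sum_{e\ni0\text{ open}}(\nabla_ef)^2\Big],\qquad f(x)=\operatorname{Re}x+\phi(\omega-x),$$
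$$G(p)=\inf_{\mathsf S}\inf_\phi\,\mathbf E_p[H_0(u)],\qquad u(x)=\mathsf Sx+\phi(\omega-x).$$
Here $\phi$ ranges over functions of finitely many sites, real-valued in the first line and complex-valued in the second. The strain $\mathsf S$ ranges over real symmetric $2\times2$ matrices of norm one.

**Theorem 1.1.** *There exists $c_0>0$ such that for all $p>1/2$ sufficiently close to $1/2$,*
$$G(p)\ge(p-\tfrac12)^{8/3-c_0}\,\sigma(p).$$
*In particular, if an elastic modulus is $(p-\frac12)^{T+o(1)}$ and $\sigma(p)=(p-\frac12)^{t+o(1)}$, then $T\le t+2\nu-c_0$.*

The main step is a statement at criticality. By [DMMY], resistances across a critical cluster of diameter $n$ are $n^{\beta+o(1)}$ for an exponent $\beta\in[3/4,4/3]$. The finite-size form of (1.1) says that torsional compliances have this same exponent. Let $\theta(x)$ be the average of $\vartheta_e$ over the open bonds at $x$, or $0$ if there are none.

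**Theorem 1.2.** *Let $p=1/2$. There exists $c>0$ such that with probability $1-O(1/n)$ the following holds. For all $a,b$ joined by an open path in $B(0,n)$ and all displacements $u$,*
$$|\theta(b)-\theta(a)|^2+n^{-2}|u(b)-u(a)-i\theta(a)(b-a)|^2\le n^{\beta-c}\sum_{x\in B(0,4n)}H_x(u).$$

Our constants are not explicit. We do not prove that $T$ exists, and we do not treat other lattices or dimensions.

### 1.3. Related work

*Elasticity of percolation.* Kantor and Webman argued that $T\ge2\nu+1$ in the plane. Limat [Li] found on deterministic fractals that the eccentricity of loops affects elastic scaling, and suggested a corresponding correction to (1.1). The physical mechanism behind our result is therefore his. We know of no earlier rigorous comparison of $T$ and $t$.

*Resistances.* Đanković, Markering, Miller and Yuan [DMMY] used [MY] to obtain the scaling limit of the resistance metric on critical clusters. Their theorem is our only input on resistances. For near-critical transport in high dimensions, see [GHL].

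*Methods.* The improvement of optimal constants was used for random metrics by Gwynne and Miller [GM]. Damron, Hanson and Sosoe [DHS] accumulated gains over many scales to bound the chemical distance. Section 3 uses five-arm sites as in [KSZ], and a counting argument in the spirit of Kesten's pattern theorem [Ke1]. Lemma 2.4 is a variant of the moment recursions of Bäumler [Ba]. Section 5 follows Kesten's approach to near-critical stability [Ke2], with a patching of functions modelled on [MY, Section 4].

### 1.4. Outline

Section 2 collects estimates on arm events and resistances. In Section 3 we show that, with high probability, a harmonic field of rotations cannot send current across an annulus without straining the bonds. In Section 4 we interpolate between the electrical and elastic energies and prove Theorem 1.2. In Section 5 we pass to $p>1/2$ and prove Theorem 1.1.

### Notation

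The constants $c,C>0$ may change from line to line. Radii are rounded to integers where necessary. We write $o^\infty(\delta)$ for a quantity that is $O(\delta^q)$ for every $q$. Each bond $e$ has a fixed orientation, and $\mathsf m_e$ is its midpoint. We take $p=1/2$ until Section 5.

## 2. Preliminaries

### 2.1. Arm events

Let $\pi_4(r,R)$ be the probability of four alternating arms from distance $r$ to distance $R$. Put $\pi_4(R)=\pi_4(1,R)$ and $N(R)=R^2\pi_4(R)$. The arms of a site start at its neighbors. By *five arms* we mean disjoint arms in the cyclic order open, closed, open, open, closed. We use the following facts from [Ke2, KSZ, SW]; see [No, Sections 3–5].

**(A1)** The RSW bounds hold. Together with the BK inequality, they imply that the number of disjoint monochromatic crossings of an annulus of fixed shape has an exponential tail.

**(A2)** The function $\pi_4$ is quasi-multiplicative with exponent $5/4$, so $N(R)\ge c(R/r)^{1/2}N(r)$ for $r\le R$. Five arms have probability $\asymp(r/R)^2$. With an additional open arm, the probability is at most $C(r/R)^{2+c}$. In a half-plane, two and three arms have probability at most $Cr/R$ and $C(r/R)^2$, respectively.

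If the arms may contain $k$ sites of the wrong color, these upper bounds lose at most a factor $C_k(1+\log(R/r))^k$. To see this, discard the dyadic annuli containing those sites and use independence.

**(A3)** Arms are *well separated* if they end in prescribed disjoint boundary intervals and have the fences of [No, Section 4]. Requiring this changes arm probabilities by a bounded factor. Well-separated arms in disjoint regions can be joined through disjoint corridors of prescribed colors. By the generalized FKG inequality, this costs a constant factor for each rectangle of bounded aspect ratio used in the corridors.

### 2.2. Electrical networks

For a set of sites $B$, let $\mathcal E_B(f)$ be the sum of $(\nabla_ef)^2$ over the open bonds with both ends in $B$. Let $R_B$ be the effective resistance in this network. A function is *harmonic in a box* if it is harmonic at all open sites of the box that are not on its boundary. Put
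$$J_B(f)=\sup_t\sum_{\substack{\{x,y\}\subset B\text{ open}\\ f(x)>t\ge f(y)}}(f(x)-f(y)).$$
This is the largest current across a level of $f$. It increases with $B$, and it is at most $1$ for the potential of a unit current.

A cluster of $\omega\cap B(z,r)$ is *large* if its diameter is at least $r/8$. We use four random variables.

- $X(z,r)$ is the sum, over the large clusters $\mathcal C$ of $B(z,r)$, of $1+\max_{x,y\in\mathcal C}R_{B(z,2r)}(x,y)$.
- $\bar X(z,r)$ is the maximum of $R_{B(z,2r)}(x,y)$ over all $x,y$ connected in $B(z,3r/2)$.
- $Y(z,r)$ is the conductance between the *electrodes* $\{\|x-z\|\le r\}$ and $\{\|x-z\|\ge2r\}$, with all electrode sites treated as open. We write $\psi_{z,r}$ for the minimizer that equals $1$ on the inner electrode and $0$ on the outer one, and set it to $0$ where it is undetermined.
- $\mathcal N(z,r)$ is the number of sites of $B(z,r)$ with four arms to distance $r$.

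**Lemma 2.1.** *Let $f$ be a function on the open sites.*

(a) *If $x,y$ are connected in $B$, then $|f(x)-f(y)|\le R_B(x,y)J_B(f)$.*

(b) *The energy of $f$ on the large clusters of $B(z,r)$ is at most $X(z,r)J_{B(z,2r)}(f)^2$. If $f$ is harmonic in $B(z,r)$, the same bound holds for $\mathcal E_{B(z,r/2)}(f)$.*

(c) *If $f$ is harmonic in $B(z,2r)$, then $J_{B(z,r)}(f)^2\le Y(z,r)\mathcal E_{B(z,2r)}(f)$.*

(d) *Let $\gamma$ be an open path from $x$ to $x'$ in a cluster of diameter greater than $2r$, and let $V$ be its $3r$-neighborhood. Then $1+R_V(x,x')\le\sum_yX(y,r)$, the sum being over $y\in r\mathbf T$ within distance $r$ of $\gamma$.*

*Proof.* Let $\bar f$ be the truncation of $f$ to an interval $I$. Integrating over the levels in $I$ gives $\mathcal E_B(\bar f)\le|I|J_B(f)$. If $I$ is the interval between $f(x)$ and $f(y)$, then also $|I|^2\le R_B(x,y)\mathcal E_B(\bar f)$, which proves (a).

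Taking $I$ to be the range of $f$ on a cluster and using (a) gives the first part of (b). The second part follows because a harmonic function is constant on each cluster that does not reach the boundary of the box.

For (c), note that $f$ is orthogonal in energy to $\psi_{z,r}\mathbf 1_{f>t}$. A bond with $f(x)>t\ge f(y)$ contributes $(f(x)-f(y))\psi_{z,r}(x)\ge0$ to this inner product. The other bonds contribute at most $(Y(z,r)\mathcal E_{B(z,2r)}(f))^{1/2}$ in absolute value.

For (d), let $y\in r\mathbf T$ be nearest to $x$. The cluster of $x$ in $B(y,r)$ is large. Move to the last site of $\gamma$ in that cluster, take one more step along $\gamma$, and repeat. No pair consisting of a box and a cluster is used twice, so the triangle inequality gives the claim. ∎

Let $Y^\circ\le Y$ be the conductance defined with the actual states of the electrode sites. For $r\le n/100$ and an integer $k\in[1.2n,1.8n]$,
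$$Y(z,n)\le\sum_{y\in r\mathbf T:\ |\|y-z\|-k|\le r}Y^\circ(y,r). \tag{2.1}$$
Indeed, the maximum of $\mathbf 1_{B(z,k)}$ and the minimizers for the terms on the right is a test function for the left side.

### 2.3. Resistance bounds

Let $\Lambda_n$ be the lattice rhombus of side $n$, and let $R_n^{\leftrightarrow}$ be the resistance between its left and right sides.

**Theorem 2.2** ([DMMY, Theorem 1.1 and Corollary 1.2]). *There are constants $\mathfrak q_n=n^{\beta+o(1)}$, with $\beta\in[3/4,4/3]$, such that the following holds. For each $m$, equip the cluster of $\Lambda_n$ with the $m$-th largest diameter with its resistance metric divided by $\mathfrak q_n$, and with its embedding divided by $n$. It converges in law, in the Gromov–Hausdorff-function topology, to a $\mathrm{CLE}_6$ gasket with its resistance metric and embedding. Moreover, $\mathbf E[R_n^{\leftrightarrow}\mid R_n^{\leftrightarrow}<\infty]\asymp\mathfrak q_n$.*

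Concerning the limit, we only use that it is compact and non-trivial, and that its embedding is continuous [MY].

**Lemma 2.3.** *The families $X(0,r)/\mathfrak q_r$ and $\mathfrak q_rY(0,r)$ are tight. For $r\le n$,*
$$c(n/r)^{1/2}\le\mathfrak q_n/\mathfrak q_r\le C(n/r)^{C}. \tag{2.2}$$

*Proof.* The number of clusters of $\Lambda_n$ with diameter at least $\delta n$ is tight by (A1). By Theorem 2.2, with probability as close to $1$ as we wish, these clusters have the following properties, with constants independent of $n$:

- their resistance diameters lie between two positive multiples of $\mathfrak q_n$;
- for any given $\epsilon$, boundedly many resistance balls of radius $\epsilon\mathfrak q_n$ cover them;
- sites at distance at least $\delta n$ are at resistance at least $c\mathfrak q_n$.

With probability bounded below, $\Lambda_n$ has a cluster of diameter at least $n/4$ that avoids its boundary. This is also a cluster of $\Lambda_{n'}$ for $n\le n'\le2n$. Hence $\mathfrak q_n\asymp\mathfrak q_{n'}$, which gives the upper bound in (2.2). The tightness of $X(0,r)/\mathfrak q_r$ now follows from the first property.

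For $Y^\circ(0,r)$ we use a standard covering argument (see [BCK]). Take a cluster of $B(0,2r)$ that meets both electrodes, and suppose that sites of different electrodes are at resistance at least $\rho\asymp\mathfrak q_r$. Cover its two electrode parts by at most $M$ balls each, of radius $\rho/16$, with centers $x_i$ and $x_j'$ in the respective parts. Let $f_{ij}$ be the potential equal to $1$ at $x_i$ and $0$ at $x'_j$. Then $\max_i\min_jf_{ij}$ is at least $3/4$ on the inner part and at most $1/4$ on the outer part, and its energy is at most $M^2/\rho$. So $\mathfrak q_rY^\circ(0,r)$ is tight, and by (2.1) so is $\mathfrak q_rY(0,r)$.

It remains to prove the lower bound in (2.2), for which we may assume $r\le n/100$. For $z\in5r\mathbf T$ in the central part of $\Lambda_n$, let $P_z$ be the event that an open left-right crossing exists and that all such crossings meet $B(z,r)$. By (A3), $\mathbf P[P_z]\ge c\pi_4(r,n)$. Also, $P_z$ implies four arms from $B(z,2r)$ to distance $n/10$, an event independent of $Y(z,r)$. So for large $M$,
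$$\mathbf P[P_z,\ Y(z,r)\le M/\mathfrak q_r]\ge c\pi_4(r,n).$$
On $P_z$, let $U$ be the set of sites joined to the right side by an open path avoiding $B(z,r)$. Pairing the unit current with $\psi_{z,r}\vee\mathbf 1_U$ shows that the current has energy at least $1/Y(z,r)$ in $B(z,2r)$. Summing over $z$ gives $\mathfrak q_n\ge c(n/r)^2\pi_4(r,n)\mathfrak q_r$, and (A2) concludes the proof. ∎

The next lemma turns tightness into moment bounds. Consider variables $0\le Z(z,r)\le Cr^{b_0}$, with $b_0\ge1$, each determined by the sites in $B(z,2r)$. For integers $n\ge K\ge100$, put $r=\lfloor n/K\rfloor$. Let $Z^{(1)}$ be the maximum of $Z(y,r)$ over $y\in r\mathbf T\cap B(z,2n)$. Let $Z^{(2)}$ be the maximum of $Z(y,r)\wedge Z(y',r)$ over such points with $\|y-y'\|>4r$. We call $Z$ *recursive* if
$$Z(z,n)\le\kappa\,\big(K^{b_0}Z^{(2)}+K^{-1/2}Z^{(1)}\big) \tag{2.3}$$
for variables $\kappa$ with a uniform exponential tail.

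**Lemma 2.4.** *Let $Z$ be recursive and $q>8$. There is $t_0$, depending only on $q$ and the constants above, with the following property. If $\lambda\ge1$ and $\mathbf P[Z(z,r)>\lambda]\le t_0^{-q}$ for all $z$ and all $r<n$, then*
$$\mathbf P[Z(z,r)>\lambda t]\le t^{-q}\qquad\text{for all }z,\ r\le n,\ t\ge t_0.$$

*Proof.* We use induction on $n$. At scales below $n$, the bound then holds for all $t\ge1$. Let $K=\lceil t^{1/(8b_0)}\rceil$. If $n<K$, then $Z(z,n)\le t$ once $t_0$ is large. Otherwise, (2.3) gives $Z(z,n)\le\lambda t$ provided that
$$\kappa\le K^{1/4}/2,\qquad Z^{(2)}\le\lambda t^{3/4},\qquad Z^{(1)}\le\lambda tK^{1/4}.$$
By independence and the induction hypothesis, these conditions fail with probability at most
$$Ce^{-cK^{1/4}}+CK^4t^{-3q/2}+CK^{2-q/4}t^{-q}.$$
This is at most $t^{-q}$ for large $t_0$. ∎

**Proposition 2.5.** *For every $q$, the variables $X(z,r)/\mathfrak q_r$, $\bar X(z,r)/\mathfrak q_r$, $\mathfrak q_rY(z,r)$ and $\mathcal N(z,r)/N(r)$ are bounded in $L^q$, uniformly in $z$ and $r$.*

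*Proof.* By Lemma 2.1(d), $X(z,n)\le\kappa\sum_yX(y,r)$, where $\kappa$ is the number of large clusters of $B(z,n)$. This number has an exponential tail by (A1). The sum is at most $CK^2X^{(2)}+CX^{(1)}$, so $X/\mathfrak q$ is recursive by (2.2). In the same way $\mathcal N/N$ is recursive, and its mean is bounded.

Next, apply (2.1) with $k\approx1.25n$ and with $k\approx1.75n$. In at least one of the two sums every term is at most $Y^{(2)}$, so $\mathfrak qY$ is recursive. Lemmas 2.3 and 2.4 now give the claim for these three variables.

For $\bar X(z,n)$, paths of diameter greater than $n/100$ are handled by Lemma 2.1(d). Any other non-trivial path lies in a large cluster of some $B(y,r)$, with $r\le n/25$ dyadic and $y\in(r/2)\mathbf T$. The maximum of $X(y,r)$ over these $y$ has $L^q$ norm at most $C(n/r)^{2/q}\mathfrak q_r$. For $q>4$, the sum of these bounds over $r$ is $O(\mathfrak q_n)$. ∎

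## 3. Stiff sites

In this section we show that a harmonic function which sends current across an annulus is, with high probability, far from being the rotation field of an unstrained displacement.

### 3.1. Setup and main statement

A *circulation* is a divergence-free flow on the open bonds. Define the *incompatibility* of $f$ in $B$ by
$$\mathcal I_B(f)=\sup_\xi\frac{\big(\sum_e\xi_e\,\nabla_ef\,\operatorname{Im}\mathsf m_e\big)^2}{\sum_e\xi_e^2},$$
where $\xi$ ranges over the non-zero circulations in $B$. If there are none, $\mathcal I_B(f)=0$. Then $\mathcal I_B^{1/2}$ is a seminorm that increases with $B$. Since $\sum_e\xi_e\nabla_ef=0$, we may subtract a constant from $\operatorname{Im}\mathsf m_e$. Hence the definition is translation invariant, and
$$\mathcal I_{B(z,r)}(f)\le Cr^2\mathcal E_{B(z,r)}(f). \tag{3.1}$$

**Proposition 3.1.** *For all $\eta,\epsilon>0$ there is $M$ such that the following holds for all $z$ and all large $r$. There is an event of probability at least $1-\eta$, determined by the sites with $r<\|x-z\|<4r$, on which every $h$ harmonic in $B(z,4r)$ satisfies*
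$$J_{B(z,2r)}(h)\le\epsilon J_{B(z,4r)}(h)+M\Big(\frac{\mathcal I_{B(z,4r)}(h)}{r^2\mathfrak q_r}\Big)^{1/2}.$$

Let $v$ be an open site with two distinguished closed neighbors. These split the remaining neighbors into two arcs. If $h$ is harmonic at $v$, let $\iota_v(h)$ be the absolute value of the net current from $v$ into either arc. We call $v$ *$(\epsilon,M,\rho)$-stiff*, for this pair of neighbors, if every $h$ harmonic in $B(v,\rho)$ satisfies
$$\iota_v(h)\le\epsilon J_{B(v,\rho)}(h)+M\Big(\frac{\mathcal I_{B(v,\rho)}(h)}{\rho^2\mathfrak q_\rho}\Big)^{1/2}.$$
This property is determined by the sites in $B(v,\rho)$.

We first describe a configuration that makes a site stiff. We then show that five-arm sites are typically stiff, and finally that an annulus can typically be cut at boundedly many five-arm sites.

### 3.2. Gates

Let $v=0$, with its distinguished pair of neighbors. Fix a scale $s$ and a small $\delta>0$, and put $d=\delta s$, $z=100s$ and $z'=110s$. A *gate* consists of four open sites
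$$a_\pm\in B(z\pm10de^{i\pi/3},d),\qquad b_\pm\in B(z'\pm10de^{i\pi/3},d)$$
with the following properties.

**(G1)** For each sign there is a circuit $\Gamma_\pm$ through $a_\pm$ and $b_\pm$ whose other sites are closed, and an open path inside it joins $a_\pm$ to $b_\pm$. The circuit lies in $B(z,20s)\cap\{\pm\operatorname{Im}x>0\}$. The region it encloses meets $\{s\le\|x-z\|\le2s\}$ only where $|\operatorname{Im}x|\ge s/2$.

**(G2)** Open paths join $a_+$ to $a_-$ in $B(z,20d)$, and $b_+$ to $b_-$ in $B(z',20d)$.

**(G3)** There is a circuit $\Gamma_0\subset B(0,500s)$ through $0,a_+,a_-$ whose other sites are closed. At $0$ it uses the distinguished neighbors. At $a_\pm$ it uses the same two neighbors as $\Gamma_\pm$, and the interiors of the two circuits lie on opposite sides there.

```
          ###############
          #  ooooooooo  #
          #  o ##### o  #
  #########  o # # # o  #
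  #       ###a## # ##b###
  0ooooooooooo   #   oooooooo
  #       ###a## # ##b###
  #########  o # # # o  #
          #  o ##### o  #
          #  ooooooooo  #
          ###############
```
*Figure 3.1. A gate. Closed paths are marked `#` and open paths `o`. Not shown: two further open arms leave $0$ to the left, and the closed arms continue outward.*

Let $X_1$ be the largest of $X(w,20d)$ and $X(w,80d)$ for $w\in\{z,z'\}$. Let $X_2$ be the sum of $X(y,s)$ over $y\in s\mathbf T\cap B(z,21s)$, and let $Y_1=Y(z,s)$. Define the event
$$\mathcal R=\{X_1\le\delta^{1/4}\mathfrak q_s,\ \ X_2\le\delta^{-1}\mathfrak q_s,\ \ Y_1\le\delta^{-1/8}/\mathfrak q_s\}.$$
It is determined by the sites in $B(z,23s)$. By (2.2) and Proposition 2.5, $\mathbf P[\mathcal R^c]=o^\infty(\delta)$ uniformly in $s\ge1/\delta$.

**Lemma 3.2.** *If there is a gate and $\mathcal R$ occurs, then $0$ is $(C\delta^{1/8},C\delta^{-1},1000s)$-stiff.*

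*Proof.* Let $V_\pm$ be the connected open network inside $\Gamma_\pm$ with terminals $a_\pm,b_\pm$. It is attached to the other open sites only at these terminals. Let $\xi_\pm$ be its unit current from $a_\pm$ to $b_\pm$, and let $R_\pm$ be its resistance.

Each box $B(y,2s)$ contains at most one terminal of $V_\pm$. The potential of $\xi_\pm$ therefore extends by a constant to the other open sites of that box without creating any current. Lemma 2.1(b) then gives $R_\pm\le X_2$.

Pairing $\xi_\pm$ with $\psi_{z,s}$ shows that it has energy at least $1/Y_1$ in $\{s\le\|x-z\|\le2s\}$. By (G1),
$$R_\pm\ge\frac1{Y_1},\qquad \ell_\pm:=\sum_e\xi_\pm(e)^2\,|\operatorname{Im}\mathsf m_e|\ge\frac s{2Y_1}. \tag{3.2}$$

Let $h$ be harmonic in $B=B(0,1000s)$, and write $J=J_B(h)$. On $V_\pm$, the current of $h$ equals $\iota_\pm\xi_\pm$ for some real number $\iota_\pm$. Conservation of current inside $\Gamma_0$ gives $\iota_0(h)=|\iota_++\iota_-|$. By (G2) and Lemma 2.1(a),
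$$|\iota_+R_+-\iota_-R_-|=|h(a_+)-h(b_+)-h(a_-)+h(b_-)|\le2X_1J.$$
If $\iota_+$ and $\iota_-$ have opposite signs, this and (3.2) give $\iota_0(h)\le2X_1Y_1J$, which suffices.

Suppose that they have the same sign. Complete $\xi_+-\xi_-$ to a circulation $\xi$ by adding the unit currents from $b_+$ to $b_-$ in $B(z',40d)$ and from $a_-$ to $a_+$ in $B(z,40d)$. Then $\sum_e\xi_e^2\le C(X_1+X_2)$.

Consider $\sum_e\xi_e\nabla_eh\operatorname{Im}\mathsf m_e$. Since $V_+$ lies above the real axis and $V_-$ lies below it, their contributions add up to $-(\iota_+\ell_++\iota_-\ell_-)$. In each of the two small boxes, $|\operatorname{Im}\mathsf m_e|\le40d$, the added current has energy at most $X_1$, and $h$ has energy at most $X_1J^2$ by Lemma 2.1(b). Therefore
$$\frac s{2Y_1}\,\iota_0(h)\le C\big((X_1+X_2)\,\mathcal I_B(h)\big)^{1/2}+80dX_1J.$$
The bounds in $\mathcal R$ give the result. ∎

### 3.3. Five-arm sites are stiff

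Fix a pair of neighbors of $0$. Let $\mathcal A(\rho)$ be the event that $0$ is open and has five arms to distance $\rho$, with the closed arms starting at this pair. Let $\mathcal A^{\rm sep}(\rho)$ be its well-separated version.

We need the following form of Kesten's separation argument. For each $\eta'>0$ there is $c>0$ such that for large $s$ and every event $E$ determined by $B(0,s/2)$,
$$\mathbf P[E\cap\mathcal A^{\rm sep}(2s)]\ge c\,\big(\mathbf P[E\cap\mathcal A(s)]-\eta's^{-2}\big). \tag{3.3}$$
Indeed, outside an event of arbitrarily small probability, the arms can be rerouted outside $B(0,s/2)$ so that they end on $\partial B(0,s)$ at well-spaced points with fences. This is [No, Lemma 15], as used in the proof of Theorem 11 there. The exceptional event depends only on sites outside $B(0,s/2)$, so it is independent of $\mathcal A(s/2)$, which has probability $O(s^{-2})$. The arms are then extended to the prescribed intervals by (A3), applied conditionally on the sites in $B(0,s/2)$.

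**Lemma 3.3.** *For all $\eta,\epsilon>0$ there is $M$ such that for all large $\rho$,*
$$\mathbf P[\mathcal A(\rho),\ 0\text{ is not }(\epsilon,M,\rho)\text{-stiff}]\le\eta\rho^{-2}.$$

*Proof.* We will choose $\delta$ and then an integer $k$. Put $s_j=2000^j\lfloor2000^{-k}\rho\rfloor$. For $j<k$, let $F_j$ be the event that $0$ is stiff at radius $1000s_j$ with the constants of Lemma 3.2. The event $E_j=\bigcap_{i<j}F_i^c$ is determined by $B(0,s_j/2)$.

If $C\delta^{1/8}\le\epsilon$, each $F_j$ implies $(\epsilon,M,\rho)$-stiffness for some $M=M(\delta,k)$. So it suffices to derive a contradiction from
$$\mathbf P[E_k\cap\mathcal A(\rho)]>\eta\rho^{-2}.$$

Fix $j<k$ and write $s=s_j$. By independence and (A2), this assumption gives $\mathbf P[E_j\cap\mathcal A(s)]\ge c\eta s^{-2}$. By (3.3),
$$\mathbf P[E_j\cap\mathcal A^{\rm sep}(2s)]\ge c_\eta s^{-2},$$
where $c_\eta$ depends only on $\eta$.

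Fix possible positions of $a_\pm,b_\pm$. Ask that each of these sites be open and have four well-separated arms to the boundary of the box of radius $4d$ concentric with its prescribed box. Ask also for five well-separated arms from $\partial B(0,1000s)$ to distance $\rho$.

Join all these arms as in Figure 3.1. The open arm of $0$ that lies alone between the closed arms runs through the gate and then outward. The closed arms pass above and below the gate and send branches to $\Gamma_\pm$. The other two open arms go to the left. Between distances $20d$ and $s$ from $z$ and $z'$ we take the corridors to be cones of fixed angles, so $O(\log(1/\delta))$ rectangles suffice. By (A3), the event $E_j\cap\mathcal A(\rho)$ occurs together with a gate at the chosen positions with probability at least $c_\eta\delta^C\pi_4(d)^4\rho^{-2}$.

Let $W$ be the number of quadruples of sites that form a gate, multiplied by the indicator of $E_j\cap\mathcal A(\rho)$. Then $\mathbf E W\ge c_\eta\delta^CN(d)^4\rho^{-2}$.

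On the other hand, $W$ is at most the product of four independent copies of $\mathcal N(\cdot,d)$ and the indicator that there are five arms both in $B(0,s)$ and from distance $1000s$ to $\rho$. These arm events are independent of the four counts, so Proposition 2.5 gives $\mathbf EW^2\le CN(d)^8\rho^{-2}$. By Cauchy–Schwarz,
$$\mathbf P[W>0]\ge c_\eta\delta^{C}\rho^{-2}.$$
The same independence gives $\mathbf P[\mathcal A(\rho)\cap\mathcal R^c]\le o^\infty(\delta)\rho^{-2}$.

Choose $\delta$ small in terms of $\eta$ and $\epsilon$. By Lemma 3.2,
$$\mathbf P[E_j\cap F_j\cap\mathcal A(\rho)]\ge c'\rho^{-2},$$
with $c'>0$ independent of $j$ and $k$. These $k$ events are disjoint, while $\mathbf P[\mathcal A(\rho)]\le C\rho^{-2}$. This is a contradiction for large $k$. ∎

### 3.4. Proof of Proposition 3.1

Let $A=\{2r<\|x-z\|\le3r\}$. By (A1), we can choose $k_0$ so that, with probability at least $1-\eta/4$, there are at most $k_0$ disjoint open crossings of $A$. We work on this event.

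Let $\Pi$ be a smallest set of sites meeting every open crossing. Let $U$ be the set of open sites of $A$ that can be reached from the inner boundary without meeting $\Pi$. Among the smallest sets $\Pi$, choose one with $U$ minimal.

By Menger's theorem there are $|\Pi|\le k_0$ disjoint open crossings, each containing exactly one site of $\Pi$. By duality there is a circuit $\Gamma\subset A$ around $B(z,2r)$ consisting of closed sites and sites of $\Pi$. It meets each crossing, so it contains $\Pi$.

*Step 1. The sites of $\Pi$ are far from the boundary and from each other.* The probability that an open crossing comes within $\delta_1^{1/4}r$ of a corner of $A$ tends to $0$ with $\delta_1$. Away from the corners, a site of $\Pi$ within $\delta_1r$ of the boundary produces three half-plane arms from distance $C\delta_1r$ to $c\delta_1^{1/4}r$. One follows its crossing, and two follow $\Gamma$, with at most $k_0$ defects. By (A2) and a union bound, this has probability $O(\delta_1^{1/2}\log^{k_0}(1/\delta_1))$. Fix $\delta_1$ so that these two events have total probability at most $\eta/4$.

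Two sites of $\Pi$ within $\delta_2r$ of each other then produce four open arms and two closed arms, with at most $k_0$ defects, from distance $C\delta_2r$ to $c\delta_1r$. By (A2) and a union bound, this has probability at most $\eta/4$ for small $\delta_2<\delta_1$. Exclude this event too, and put $\rho=\delta_2r/2$.

*Step 2. The sites of $\Pi$ have five arms.* Let $v\in\Pi$. There are two paths in $U\cup\{v\}$ from the inner boundary to $v$ that meet only at $v$. Otherwise, by Menger's theorem, a single site $v'\in U$ would meet all such paths. Replacing $v$ by $v'$ would then give a cut of the same size with a smaller set $U$.

These two paths lie inside $\Gamma$. The crossing through $v$ supplies an open arm outside $\Gamma$, and $\Gamma$ supplies two closed arms. So $v$ has five arms to distance $\rho$.

*Step 3. Conclusion.* Apply Lemma 3.3 with $\epsilon/k_0$ in place of $\epsilon$ and a small multiple of $\eta\delta_2^2$ in place of $\eta$. Take a union bound over the sites of $A$ and their pairs of neighbors. With probability at least $1-\eta$, we obtain a circuit in $A$ around $B(z,2r)$ that is closed except at no more than $k_0$ mutually non-adjacent sites, each of which is $(\epsilon/k_0,M',\rho)$-stiff for its two neighbors on the circuit. The existence of such a circuit is the required event.

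Consider the network of open bonds having an endpoint strictly inside the circuit. In this network $h$ is harmonic except at the open sites $v$ of the circuit, where its divergence is $\pm\iota_v(h)$. The current across any level is therefore at most $\sum_v\iota_v(h)$. Hence $J_{B(z,2r)}(h)\le\sum_v\iota_v(h)$, and stiffness together with (2.2) gives the proposition. ∎

## 4. Comparison of the two energies

In this section we prove Theorem 1.2. We first show that every point lies in a good box on at least half of all scales. We then use these boxes to control an interpolation between the electrical and elastic energies. Throughout, $j_n=\lfloor\log_2n\rfloor$.

### 4.1. Good boxes

Given $\epsilon_0$ and $M_0$, we call $(x,r)$ *good* if $r\ge8$ and every $h$ harmonic in $B(x,8r)$ satisfies
$$\mathcal E_{B(x,r)}(h)\le\epsilon_0\,\mathcal E_{B(x,8r)}(h)+M_0r^{-2}\,\mathcal I_{B(x,8r)}(h). \tag{4.1}$$

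**Proposition 4.1.** *For each $\epsilon_0>0$ there is $M_0\ge1$ such that the following holds with probability $1-O(1/n)$. For every $x\in B(0,4n)$, the pair $(x,2^j)$ is good for at least $j_n/2$ of the indices $j\in\{1,\dots,j_n\}$.*

*Proof.* Fix $x$ and write $r=2^j$. Cover the bonds of $B(x,r)$ that are not in $B(x,r/2)$ by boundedly many boxes $B(y,r/32)$ with $r/2\le\|y-x\|\le r$. Let $Z_j$ be the sum of the corresponding variables $X(y,r/16)$. For $0\le j<7$, let $Z_j$ be a large constant instead. By Lemma 2.1(b), every $h$ harmonic in $B(x,2r)$ satisfies
$$\mathcal E_{B(x,r)}(h)\le J_{B(x,2r)}(h)^2\sum_{k\le j}Z_k. \tag{4.2}$$

Fix $M_1,\eta,\epsilon$. We say that $j$ *spoils* $j$ if $r<8$, or the event of Proposition 3.1 fails at $(x,r)$, or $Y(x,4r)>M_1/\mathfrak q_r$. For $k\ge0$, we also say that $j$ spoils $j+k$ if $Z_j>M_12^{k/4}\mathfrak q_r$.

If $j$ is not spoiled, then $\sum_{k\le j}Z_k\le CM_1\mathfrak q_r$ by (2.2). Combining (4.2), Proposition 3.1 and Lemma 2.1(c), we get
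$$\mathcal E_{B(x,r)}(h)\le CM_1^2\epsilon^2\,\mathcal E_{B(x,8r)}(h)+CM_1M^2r^{-2}\,\mathcal I_{B(x,8r)}(h).$$

Let $\zeta_j$ be the number of indices spoiled by $j$. By Proposition 2.5, we can choose $M_1$ and $\eta$, independently of $\epsilon$, so that $\mathbf Ee^{100\zeta_j}\le2$ for all large $j$. The remaining $\zeta_j$ are bounded. Now choose $\epsilon$ with $CM_1^2\epsilon^2\le\epsilon_0$. Then unspoiled indices are good for a suitable $M_0$.

The variable $\zeta_j$ depends only on sites at distance strictly between $2^{j-2}$ and $2^{j+3}$ from $x$. So the $\zeta_j$ in each residue class modulo $5$ are independent. By the inequalities of Hölder and Markov,
$$\mathbf P\Big[\sum_{j\le j_n}\zeta_j>j_n/2\Big]\le C2^{j_n/5}e^{-10j_n}=O(n^{-3}).$$
A union bound over $x$ completes the proof. ∎

### 4.2. Proof of Theorem 1.2

We now let $\theta$ be an arbitrary real function. For a bond $e=(x,y)$ and a point $w$, put
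$$D_e=u(y)-u(x)-\tfrac i2(\theta(x)+\theta(y))(y-x),\qquad g_x(w)=u(x)+i\theta(x)(w-x).$$
Thus $g_x$ is the infinitesimal rigid motion attached to $x$, and
$$g_y(w)-g_x(w)=D_e-i(\mathsf m_e-w)\nabla_e\theta. \tag{4.3}$$
Pairing (4.3) with a circulation and taking real parts gives
$$\mathcal I_B(\theta)\le\sum_{e\subset B}|D_e|^2. \tag{4.4}$$
Here and below, sums over bonds are restricted to open bonds. Define
$$\widehat H_B(u,\theta)=\sum_{e\subset B}\big((\nabla_e\theta)^2+|D_e|^2\big).$$
If $\theta$ is the average rotation from Section 1.2, then $\widehat H_B(u,\theta)\le C\sum_{x\in B}H_x(u)$. So Theorem 1.2 follows from the next statement, in which $\Phi(x)=(\theta(x),g_x(0)/n)\in\mathbf R\times\mathbf C$.

**Proposition 4.2.** *There is $c_1\in(0,\beta)$ such that, with probability $1-O(1/n)$,*
$$|\Phi(b)-\Phi(a)|^2\le n^{\beta-c_1}\widehat H_{B(0,4n)}(u,\theta)$$
*for all $u,\theta$ and all $a,b$ joined by an open path in $B(0,n)$.*

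*Proof.* We will choose $\epsilon_0$ and a small $\mu\in(0,1/10)$. We work on the event of Proposition 4.1 and on the event that
$$X(z,r)+\bar X(z,r)\le n^{\mu/10}r^\beta\qquad\text{for all }z\in B(0,n),\ r\le n. \tag{4.5}$$
By Proposition 2.5, (4.5) fails with probability $o^\infty(1/n)$.

*Step 1. The interpolation.* Fix $a,b$. Let $d(x)$ be the minimum of $n$ and the distance from $x$ to $\{a,b\}\cup\partial B(0,4n)$.

For $0\le j<j_n$, let $r_j=2^{j_n-j}$. Among the sites $x\in B(0,4n)$ with $d(x)\ge100r_j$ and $(x,r_j)$ good, select a maximal $r_j/4$-separated set. Let $\chi_j$ be a $C/r_j$-Lipschitz function with values in $[0,1]$ that equals $1$ within distance $r_j/4$ of this set and $0$ beyond distance $r_j/2$. For $0\le\tau\le j_n$, put
$$s_\tau=2^{j_n-\tau},\qquad w_\tau(x)=\exp\Big(-\mu\Big[j_n-\log_2(1+d(x))+\int_0^\tau\chi_{\lfloor\tau'\rfloor}(x)\,d\tau'\Big]\Big).$$
We evaluate $w_\tau$ and $\chi_j$ on a bond at its initial point.

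By Proposition 4.1, each $x$ has $\chi_j(x)=1$ for at least $\log_2(1+d(x))-j_n/2-C$ values of $j$. Therefore
$$w_{j_n}\le Ce^{-\mu j_n/2}. \tag{4.6}$$
Moreover, if $\tau\le j+1$ and $x$ is selected at step $j$, then $\log w_\tau$ oscillates by at most $C\mu$ on $B(x,8r_j)$. This is because the Lipschitz constants of $\chi_0,\dots,\chi_j$ sum to $O(1/r_j)$.

Fix a unit vector $\Phi_*$. Let $\mathcal M(\tau)$ be the minimum of $P+Q$ subject to $\Phi(b)-\Phi(a)=\Phi_*$, where
$$P=\sum_{e\subset B(0,4n)}w_\tau(e)(\nabla_e\theta)^2,\qquad Q=s_\tau^{-2}\sum_{e\subset B(0,4n)}w_\tau(e)|D_e|^2.$$
The kernel of this quadratic form does not depend on $\tau$. So $\mathcal M$ is continuous and is smooth on each interval $(j,j+1)$. There its derivative is found by differentiating the form at a minimizer:
$$\mathcal M'(\tau)\ge(\log4-\mu)Q-\mu\sum_e\chi_j(e)w_\tau(e)(\nabla_e\theta)^2. \tag{4.7}$$

*Step 2. The minimizer in a good box.* Let $x$ be selected at step $j$. Write $r=r_j$, $s=s_\tau\in[r/2,r]$ and $B=B(x,8r)$. Decompose $\theta=h+\varphi$, where $h$ is harmonic in $B$ and $\varphi$ vanishes off the interior of $B$.

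Vary $(u,\theta)$ in the direction $(i(\cdot-x)\varphi,\varphi)$. This preserves the constraint and changes $D_e$ at rate $i(\mathsf m_e-x)\nabla_e\varphi$. Hence
$$\sum_{e\subset B}w_\tau(e)\Big(\nabla_e\theta+s^{-2}\operatorname{Re}\big(\overline{D_e}\,i(\mathsf m_e-x)\big)\Big)\nabla_e\varphi=0.$$
We also have $\sum_e\nabla_e\theta\,\nabla_e\varphi=\mathcal E_B(\varphi)$, and $w_\tau(e)/w_\tau(x)=1+O(\mu)$ on $B$. By Cauchy–Schwarz,
$$\mathcal E_B(\varphi)\le C\mu^2\mathcal E_B(\theta)+Cs^{-2}\sum_{e\subset B}|D_e|^2.$$
By (3.1) and (4.4), $\mathcal I_B(h)\le2\sum_{e\subset B}|D_e|^2+Cr^2\mathcal E_B(\varphi)$. Also $\mathcal E_B(h)\le\mathcal E_B(\theta)$. Applying (4.1) to $h$, we obtain
$$\mathcal E_{B(x,r)}(\theta)\le C(\epsilon_0+M_0\mu^2)\mathcal E_B(\theta)+CM_0s^{-2}\sum_{e\subset B}|D_e|^2.$$

Multiply by $w_\tau(x)$ and sum over the selected sites. Their boxes have bounded overlap, so for an absolute constant $C_1$,
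$$\sum_e\chi_j(e)w_\tau(e)(\nabla_e\theta)^2\le C_1(\epsilon_0+M_0\mu^2)P+C_1M_0Q.$$
Take $\epsilon_0=1/(20C_1)$, which determines $M_0$. Then choose $\mu$ so that $C_1M_0\mu^2\le1/20$ and $\mu(1+C_1M_0)\le1$. Now (4.7) gives $\mathcal M'\ge-\mu\mathcal M/10$, and thus
$$\mathcal M(j_n)\ge e^{-\mu j_n/10}\mathcal M(0). \tag{4.8}$$

*Step 3. The initial value.* Let $I$ be the unit current from $a$ to $b$ in $\omega\cap B(0,2n)$. Its energy is at most $\bar X(0,n)$.

For $r\le n/8$, its energy in $B(a,r)$ is at most $X(a,2r)+\bar X(a,2r)$. Indeed, if the cluster carrying $I$ leaves $B(a,2r)$, we use Lemma 2.1(b). If it does not, the total energy is at most $\bar X(a,2r)$. The same bound holds near $b$.

We have $1/w_0\le C(n/(1+d))^{2\mu}$ and $2\mu<\beta$. Summing over dyadic distances and using (4.5) gives
$$\sum_eI_e^2/w_0(e)\le Cn^{\beta+\mu/10}.$$
By (4.3), $|\nabla_e\Phi|^2\le C((\nabla_e\theta)^2+s_0^{-2}|D_e|^2)$. Since $\Phi_*=\sum_eI_e\nabla_e\Phi$, Cauchy–Schwarz yields $\mathcal M(0)\ge cn^{-\beta-\mu/10}$.

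*Step 4. Conclusion.* Since $s_{j_n}=1$, (4.6) and (4.8) show that every pair $(u,\theta)$ satisfying the constraint has
$$\widehat H_{B(0,4n)}(u,\theta)\ge ce^{\mu j_n/2}\mathcal M(j_n)\ge ce^{2\mu j_n/5}n^{-\beta-\mu/10}.$$
For large $n$ this is at least $n^{-\beta+\mu/3}$. By homogeneity, the proposition holds with $c_1=\mu/3$. ∎

## 5. The near-critical regime

In this section we deduce Theorem 1.1. We bound $G(p)$ from below by coarse-graining at the correlation length. We bound $\sigma(p)$ from above by showing that critical conductance estimates remain valid up to that length.

### 5.1. Setup and main statements

Let $p\in(1/2,3/4)$, and couple the configurations so that $\omega_{1/2}\subset\omega_p$. Sites of $\omega_p\setminus\omega_{1/2}$ are called *added*. An added site is *$r$-important* if it has four alternating arms to distance $r$, two of them $p$-open and two of them $1/2$-closed. Let $L=L(p)$ be Kesten's correlation length. We use two standard inputs.

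**(N1)** ([Ke2, SW, No, We].) We have $(p-\frac12)N(L)\asymp1$ and $L=(p-\frac12)^{-4/3+o(1)}$. Uniformly on scales up to $L$, (A1) and the half-plane two-arm bound hold for $\omega_p$, and its four-arm probabilities are comparable to the critical ones. An annulus of fixed shape and size $KL$ contains a $p$-open circuit around its hole with probability tending to $1$ as $K\to\infty$, uniformly in $p$.

**(N2)** ([GPS, Lemma 8.4]; see also [DSV, Lemma 6.3].) For $r\le KL$, a given site is $r$-important with probability at most $C_K(p-\frac12)\pi_4(r)$.

We will also use the following *shortcut property*. Suppose that a simple $p$-open path passes through an added site $v$ that is not $r$-important, and leaves $B(v,r)$ in both directions. Consider its two pieces from $v$ to $\partial B(v,r)$. By duality, they are joined in $B(v,r)\setminus\{v\}$ by a path whose interior sites are $1/2$-open. So $v$ can be bypassed without using any new added site.

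**Proposition 5.1.** *For $p$ close to $1/2$, we have $G(p)\ge cL^{-2-\beta+c_1}$.*

**Proposition 5.2.** *For $p$ close to $1/2$, we have $\sigma(p)\le C/\mathfrak q_L$.*

*Proof of Theorem 1.1.* Since $\mathfrak q_L=L^{\beta+o(1)}$, the two propositions give $G(p)\ge L^{-2+c_1-o(1)}\sigma(p)$. By (N1), the theorem holds with $c_0=c_1$. ∎

### 5.2. The elastic modulus

*Proof of Proposition 5.1.* Let $\ell=\lceil KL\rceil$. Call $z\in2\ell\mathbf T$ *sound* if both of the following hold:

- there is a $p$-open circuit $\gamma_z$ around $B(z,2\ell)$ in $B(z,3\ell)$ with at most $k$ added sites;
- Proposition 4.2 holds for $\omega_{1/2}$ with center $z$ and $n=3\ell$.

By (N1), for large $K$ there is likely to be a $p$-open circuit around $z$ at distance between $2.2\ell$ and $2.8\ell$. Consider the $p$-open circuits around $B(z,2\ell)$ in $B(z,3\ell)$ whose added sites all lie in that thinner annulus, and take one with the fewest added sites. By the shortcut property, each of them is $\ell/10$-important. By (N2), the expected number of such sites is at most $C_K$.

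Choosing $K$, then $k$, and then $p$ close to $1/2$, we can therefore make the probability of soundness as close to $1$ as we wish. Soundness has a bounded range of dependence. By [LSS], the diameters of clusters of unsound points have a uniform exponential tail. Let $\rho_z$ be one plus the largest diameter, in units of $2\ell$, of an unsound cluster adjacent to $z$.

Let $u(x)=\mathsf Sx+\phi(\omega_p-x)$, and let $\theta$ be its average rotation in $\omega_p$. Both $\phi$ and $\theta$ are bounded. Put
$$\mathcal H_z=\sum_{x\in B(z,12\ell)}H_x(u),\qquad\Theta=\ell^{\beta-c_1}.$$
For sound $z$, apply Proposition 4.2 to the $1/2$-open stretches of $\gamma_z$, and (4.3) to the bonds at its added sites. This gives, for $x,y\in\gamma_z$ and every point $w$,
$$|g_x(w)-g_y(w)|\le C(\ell+|w-z|)(\Theta\mathcal H_z)^{1/2}. \tag{5.1}$$
The circuits of adjacent sound points intersect.

Fix a lattice direction $\mathsf e$ with $|\mathsf e|=1$. A rigid motion does not change lengths to first order, so $F(x)=\operatorname{Re}(\bar{\mathsf e}\,g_x(w))$ is the same for all $w\in\mathbf R\mathsf e$.

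Follow the segment from $0$ to $2\ell m\mathsf e$ in $2\ell\mathbf T$, passing each unsound cluster that it meets along the cluster's outer boundary. After erasing loops, we get a path of sound points, each point $z$ of which is within $2\ell\rho_z$ of the segment. Its ends are within $o(m)$ of the ends of the segment, in probability as $m\to\infty$. So the increment of $F$ between its first and last circuits is $2\ell m\operatorname{Re}(\bar{\mathsf e}\,\mathsf S\mathsf e)+o(m)$.

By (5.1), this increment is at most $C\ell\sum_z\rho_z(\Theta\mathcal H_z)^{1/2}$ in absolute value, where the sum is over all $z$ within $2\ell\rho_z$ of the segment. By stationarity and Cauchy–Schwarz, the expectation of this bound is at most $C\ell m(\Theta\,\mathbf E\mathcal H_0)^{1/2}$. Letting $m\to\infty$ gives
$$\operatorname{Re}(\bar{\mathsf e}\,\mathsf S\mathsf e)^2\le C\Theta\ell^2\,\mathbf E[H_0(u)].$$
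The three lattice directions determine a symmetric matrix, so the left side is bounded below for at least one of them. ∎

### 5.3. The conductivity

From now on, $X$ and $Y$ refer to $\omega_p$. By (N1), $X/\mathfrak q$ and $\mathfrak qY$ remain recursive on scales up to $L$.

**Lemma 5.3.** *For every $q$, the variables $X(0,n)/\mathfrak q_n$ are bounded in $L^q$, uniformly in $p$ and $n\le L$.*

*Proof.* Let $q>8$ and let $t_0$ be as in Lemma 2.4. It suffices to find $\lambda$ with $\mathbf P[X(0,n)>\lambda\mathfrak q_n]\le t_0^{-q}$ for all $n\le L$. We use induction on $n$. Let $K$ be a large constant and $r=\lfloor n/K\rfloor$. The case $n\le100K$ is covered by taking $\lambda$ large.

Let $x,x'$ lie in a large cluster of $B(0,n)$. Consider the $p$-open paths between them in $B(0,n+r)$ whose added sites lie in $B(0,n)$. Take a simple one with the fewest added sites, and remove its maximal initial and final pieces of diameter at most $r/4$.

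Each removed piece lies in a large cluster of some $B(y,r)$ with $y\in r\mathbf T$. By the shortcut property, every added site strictly between the pieces is $r/8$-important. Therefore
$$X(0,n)\le\kappa\Big(1+(1+\mathcal S)(2+\bar X_{1/2})+2\max_yX(y,r)\Big).$$
Here $\kappa$ is the number of large clusters, $\mathcal S$ is the number of $r/8$-important sites in $B(0,n)$, and $\bar X_{1/2}$ is $\bar X(0,n)$ evaluated in $\omega_{1/2}$.

Choose $k$ with $\mathbf P[\kappa>k]\le t_0^{-q}/3$. By the induction hypothesis, Lemma 2.4 and (2.2),
$$\mathbf P\Big[\max_yX(y,r)>\frac{\lambda\mathfrak q_n}{4k}\Big]\le CK^2(cK^{1/2}/k)^{-q}.$$
This is at most $t_0^{-q}/3$ for a large $K$ that does not depend on $\lambda$. Finally, $\mathbf E\mathcal S\le C_K$ by (N2), and $\bar X_{1/2}/\mathfrak q_n$ is tight. So a large choice of $\lambda$ closes the induction. ∎

Fix $1000\le n\le L$. Let $\bar\omega$ be $\omega_p$ with both electrodes of $Y(0,n)$ opened, and let $\bar{\mathcal E}$ denote its energy. For $r\le n/100$, let $\bar{\mathcal N}(y,r)$ be the number of non-electrode sites in $B(y,r)$ that have four arms in $\bar\omega$ to distance $r$.

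**Lemma 5.4.** *For every $q$, the variables $\bar{\mathcal N}(y,r)/N(r)$ are bounded in $L^q$, uniformly in $y,r,n,p$.*

*Proof.* The family is recursive, so by Lemma 2.4 it suffices to bound its mean. Sites at distance at least $r/10$ from the electrodes contribute $O(N(r))$.

Let $v$ be at distance $d<r/10$ from an electrode. Let $\rho$ be the minimum of $r$ and the distance from $v$ to the nearest corner of that electrode. Four arms in $\bar\omega$ give four arms in $\omega_p$ to distance $d-1$. The closed arms avoid the electrode, and so does one of the open arms, because the closed arms separate the two open ones. If $\rho\ge10d$, we thus also get two half-plane arms from distance $2d$ to $\rho/2$.

The probability for $v$ is therefore at most $C\pi_4(d)\min(1,d/\rho)$. By (A2), summing over $v$ gives at most
$$C\sum_{d\le r}d\,\pi_4(d)\big(1+\log(r/d)\big)\le CN(r).\qquad∎$$

**Lemma 5.5.** *Let $8\le s\le n/100$. Let $v$ be a closed non-electrode site that does not have four arms in $\bar\omega$ to distance $s$, and let $\|y-v\|\le s/16$. Then opening $v$ increases $Y(0,n)$ by at most*
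$$4X(y,2s)\,Y(y,s/4)\,\bar{\mathcal E}_{B(y,4s)}(\psi_{0,n}).$$

*Proof.* Write $\psi=\psi_{0,n}$. Replacing $\psi$ by $1-\psi$ and exchanging the electrodes if necessary, we may assume that $B(y,4s)$ avoids the electrode on which $\psi=0$.

At most one cluster $\mathcal C$ of $\bar\omega\cap B(v,s)$ adjacent to $v$ reaches $\partial B(v,s)$. The other adjacent clusters are entire clusters of $\bar\omega$ without electrode sites, so we may give them any constant value. If $\mathcal C$ does not exist, there is nothing to prove.

Let $m_-$ and $m_+$ be the minimum and maximum of $\psi$ on $\mathcal C$. On $\mathcal C$, replace $\psi$ by
$$\psi\vee\big(m_-+(m_+-m_-)\psi_{y,s/4}\big).$$
Give $v$ and the other adjacent clusters the value $m_+$. This preserves the electrode values and the values on $\partial B(v,s)$. The new bonds at $v$ have zero energy, and the energy of bonds with an end in the electrode does not increase. So the total increase is at most $(m_+-m_-)^2Y(y,s/4)$.

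If $\mathcal C$ avoids the electrode, it lies in a large cluster of $B(y,2s)$. Then
$$(m_+-m_-)^2\le X(y,2s)\,\bar{\mathcal E}_{B(y,4s)}(\psi).$$
Otherwise $m_+=1$, and we may assume $m_-<1$. A site of $\mathcal C$ with value $m_-$ is joined by an open path in $B(v,s)$ to a neighbor of the electrode. By minimality of $\psi$, it is also joined through non-electrode sites to the other electrode, so its cluster in $B(y,2s)$ is large. Adding the last bond into the electrode gives the same bound with a factor $4$. ∎

*Proof of Proposition 5.2.* Let $t_0$ be given by Lemma 2.4 with $q=25$. Choose $\lambda\ge1$ so that $\mathbf P_{1/2}[\mathfrak q_nY(0,n)>\lambda/2]\le t_0^{-q}/2$ for all $n$, and so that $\mathfrak q_nY(0,n)\le\lambda$ deterministically for $n<1000$. We claim that for a small constant $c_2>0$,
$$\mathbf P_p[\mathfrak q_nY(0,n)>\lambda]\le t_0^{-q}\qquad\text{for all }n\le c_2L. \tag{5.2}$$

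Suppose that this holds below $n$. By monotonicity it also holds below $n$ for every $p'\in[1/2,p]$. Lemma 2.4 then gives $\|\mathfrak q_rY(0,r)\|_{24}\le C\lambda$ under $\mathbf P_{p'}$ for all $r\le n$.

By Russo's formula, $\frac d{dp'}\mathbf E_{p'}Y(0,n)$ is the sum over non-electrode sites $v$ of the expected difference between $Y(0,n)$ with $v$ open and with $v$ closed. Classify $v$ by the smallest dyadic $s\in[8,n/100]$ for which it does not have four arms in $\bar\omega$ to distance $s$. This classification does not depend on the state of $v$.

If such an $s$ exists, we condition on $v$ being closed and apply Lemma 5.5, with $y\in(s/8)\mathbf T$ nearest to $v$. If not, we condition on $v$ being open and bound the difference by $Y(0,n)$. Each conditioning costs at most a factor $4$. For each $s$, the boxes $B(y,4s)$ have bounded overlap, so
$$\frac d{dp'}\mathbf E_{p'}Y(0,n)\le C\,\mathbf E_{p'}\Big[Y(0,n)\sum_s\max_y\big(1+\bar{\mathcal N}(y,s/2)\big)\big(1+X(y,2s)Y(y,s/4)\big)\Big].$$
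By Lemmas 5.3 and 5.4 and Hölder's inequality, the maximum at scale $s$ has $L^8$ norm at most $C\lambda(n/s)^{1/4}N(s)$. By (A2), these bounds sum to at most $C\lambda N(n)$. Integrating over $p'$ and using (N1), we obtain
$$\mathfrak q_n\big(\mathbf E_pY(0,n)-\mathbf E_{1/2}Y(0,n)\big)\le C\lambda^2(p-\tfrac12)N(n)\le C\lambda^2c_2^{1/2}.$$
For small $c_2$, Markov's inequality in the monotone coupling gives (5.2) at scale $n$. This proves the claim. In particular, $\mathbf E_pY(0,n)\le C/\mathfrak q_L$ for $n=\lfloor c_2L\rfloor$.

It remains to construct a test function for $\sigma(p)$. For each of the $n^2$ cosets $\Xi$ of $n\mathbf T$, put
$$f_\Xi(x)=\max\{\operatorname{Re}z+20n\,\psi_{z,n}(x):z\in\Xi,\ \|z-x\|\le3n\}.$$
Some $z\in\Xi$ has $\psi_{z,n}(x)=1$, so the maximum is attained at a point with $\|z-x\|<2n$. That point is also admissible for the neighbors of $x$. Hence
$$(\nabla_ef_\Xi)^2\le400n^2\sum_{z\in\Xi}(\nabla_e\psi_{z,n})^2.$$
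The average of $f_\Xi$ over the cosets has the form $\operatorname{Re}x+\phi(\omega-x)$, with $\phi$ depending on finitely many sites. By Jensen's inequality and translation invariance, its energy density is at most $C\,\mathbf E_pY(0,n)\le C/\mathfrak q_L$. ∎
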